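\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}

\def\Z{\mathbb{Z}}
\def\NP{\mathsf{NP}}
\def\eps{\varepsilon}
\def\wt{\widetilde}

\begin{document}
\title{Shortest addition chains: Hardness for a single integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell(n)$ be the length of a shortest addition chain for $n$, that is, the least number of multiplications that compute $x^n$ from $x$. Downey, Leong and Sethi proved in 1981 that the analogous problem for a list of integers is $\NP$-complete, and the case of one integer has remained open. We prove that computing $\ell(n)$ from the binary expansion of $n$ is $\NP$-hard under randomized reductions with one-sided error. In particular, there is no polynomial-time algorithm for $\ell(n)$ unless $\NP=\mathsf{ZPP}$. The same holds for approximating $\ell(n)-\lfloor\log_2 n\rfloor$ within some constant factor. The proof concatenates many multipliers into one integer, at random positions, and shows that a shortest chain for that integer must produce almost all of them separately.
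\end{abstract}

\maketitle

\section{Introduction}

An \emph{addition chain} of length $\ell$ for a positive integer $n$ is a sequence
\begin{equation}\label{eq:chain}
1=a_0,\ a_1,\ \dots,\ a_\ell=n,\qquad a_i=a_{i'}+a_{i''}\quad\text{with } i',i''<i .
\end{equation}
The least possible length is denoted $\ell(n)$. It is the number of multiplications needed to raise to the power $n$, and also the number of additions needed to multiply by $n$. Put $\lambda(z)=\lfloor\log_2 z\rfloor$ for real $z>0$. No step can do better than doubling the largest term, so
\[ s(n)=\ell(n)-\lambda(n) \]
is nonnegative. It is called the number of \emph{small steps}. Our general reference is Knuth \cite[\S4.6.3]{Knuth}.

\begin{quest}\label{q:main}
Can $\ell(n)$ be computed in time polynomial in $\log n$?
\end{quest}

The binary method shows that $s(n)$ is less than the number of ones in the binary expansion of $n$. Three examples indicate why the digits tell us little more than this.

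\begin{eg}
If $n=(2^a+1)(2^b+1)$ with $a>b\ge 2$, then $n$ has four ones but $s(n)\le2$. A coincidence among the positions of the digits has saved a step.
\end{eg}

\begin{eg}\label{ex:dense}
The integer $2^{2^k}-1=\prod_{i<k}(2^{2^i}+1)$ has $2^k$ ones and needs at most $k$ small steps. Adding $1$ to it erases all of these ones. Thus a chain can cheaply create long dense patterns and later cancel them by carries.
\end{eg}

\begin{eg}
We have $\ell(382)=\ell(191)=11$, so appending a digit need not increase the length.
\end{eg}

\subsection{Chains with several targets}
Suppose that a chain is required to contain each of several given integers. Minimizing its length is then known to be hard.

\begin{thm}[Downey, Leong and Sethi \cite{DLS}]\label{th:DLS}
It is $\NP$-complete to decide, given $n_1,\dots,n_k$ and $\ell$, whether some addition chain of length at most $\ell$ contains all of $n_1,\dots,n_k$.
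\end{thm}

This theorem is sometimes quoted as an answer to Question~\ref{q:main}, but its proof needs $k$ to grow. The lower bound there rests on the fact that each $n_i$ must occur as a term. When $k=1$, we are told only the last term.

\subsection{Chains with one target}
Brauer \cite{Brauer} gave an efficient construction of chains of length $(1+o(1))\log_2 n$, and Erd\H{o}s \cite{Erdos} showed by counting that its second-order term is optimal for almost all $n$. For individual $n$, Sch\"onhage \cite{Schonhage} bounded $s(n)$ below by the logarithm of the number of ones, up to an additive constant. Hansen \cite{Hansen} analyzed integers whose ones are separated by gaps that are exponentially large in the number of ones. Such gaps prevent the cancellations of Example~\ref{ex:dense}, but a polynomial-time reduction cannot afford them. To our knowledge, no hardness result for Question~\ref{q:main} has been proved.

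Our starting point comes from a different subject. Bogart, Goodrick, Nguyen and Woods \cite{BGNW}, adapting a device of Glivick\'y and Pudl\'ak \cite{GP}, transfer hardness from Presburger formulas with many multipliers $\delta_0,\dots,\delta_r$ to formulas with just two. They form the concatenation $\sum_j\delta_jb^j$ in a large base $b$. One multiplication by this number performs all the multiplications by the $\delta_j$, and division with remainder separates the results.

We also replace many multipliers by their concatenation,
\begin{equation}\label{eq:concat}
n=\delta_02^L+\sum_{j=1}^t\delta_j2^{e_j}.
\end{equation}
An addition chain cannot divide, and it is under no obligation to treat the summands separately. We force it to do so by choosing the positions $e_j$ at random. A chain must then spend a step on almost every $e_j$, and that step exhibits $\delta_j$ as a product of two numbers taken from a short list. We choose the $\delta_j$ so that finding such a short list is hard.

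\subsection{Summary of results}

\begin{thm}\label{th:main}
There are a constant $\eta>0$ and a randomized polynomial-time algorithm which maps a Boolean formula $\varphi$ to positive integers $n$ and $s$, written in binary, such that:
\begin{itemize}
\item[i)] if $\varphi$ is satisfiable, then always $s(n)\le s$;
\item[ii)] if $\varphi$ is not satisfiable, then $s(n)>(1+\eta)s$ with probability at least $2/3$.
\end{itemize}
\end{thm}

This answers Question~\ref{q:main} in the negative, under a standard assumption, and it rules out good approximations as well.

\begin{cor}\label{cor:exact}
If $\ell(n)$ is computable in time polynomial in $\log n$, then $\NP=\mathsf{ZPP}$. If it is so computable by a randomized algorithm with bounded error, then $\NP=\mathsf{RP}$.
\end{cor}

\begin{cor}\label{cor:approx}
For some constant $c>0$, the same conclusions hold for approximating $s(n)$ within a factor $1+c$, and for approximating $\ell(n)$ within an additive error $(\log_2 n)^c$.
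\end{cor}

We do not obtain a deterministic reduction. Randomness and counting arguments have also been used to prove hardness of circuit minimization for multi-output and partial functions \cite{ILO,Hirahara}, although no result from those papers is needed here.

\subsection{Structure of the rest of the paper}
Section~\ref{sec:proof} gives the reduction and proves it correct, assuming one statement about random concatenations, Proposition~\ref{prop:recover}. That statement does not depend on the reduction and is proved in Section~\ref{sec:recover}. Section~\ref{sec:summary} compares the theorem with the tractable cases. Throughout, $[m]=\{1,\dots,m\}$.

\section{Proof of Theorem \ref{th:main} and its corollaries}\label{sec:proof}

\subsection{A covering problem}
The only hardness result we import is the following. It builds on work of Feige \cite{Feige} and Trevisan \cite{Trevisan}, and it holds with a gap of $\ln B-O(\ln\ln B)$.

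\begin{thm}[Chleb\'ik and Chleb\'ikov\'a \cite{CC}]\label{th:dom}
For every constant $C$ there is a $B$ for which the following is $\NP$-hard. Given a graph of maximum degree at most $B$ and an integer $\kappa_0$, distinguish the case that its domination number is at most $\kappa_0$ from the case that it exceeds $C\kappa_0$.
\end{thm}

A family of edges of a hypergraph is \emph{intersecting} if any two of its members meet.

\begin{lem}\label{lem:gap}
There are constants $f\ge3$ and $\eps_0>0$ for which the following is $\NP$-hard. Given an $f$-uniform hypergraph with $N$ distinct edges and an integer $\kappa$ with $\eps_0N\le\kappa\le N$, distinguish between:
\begin{itemize}
\item[\textup{(Yes)}] some set of at most $\kappa$ vertices meets every edge;
\item[\textup{(No)}] any collection of at most $200\kappa$ intersecting families leaves out more than $\eps_0N$ edges.
\end{itemize}
\end{lem}

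\begin{proof}
Apply Theorem~\ref{th:dom} with $C=401$ and put $f=B+2$. If the graph has $n_0$ vertices, we may assume $n_0/f\le\kappa_0\le n_0$, since otherwise the answer is immediate. Pad each closed neighborhood with new vertices until it has $f$ elements, and call the resulting $n_0$ sets \emph{base edges}. Every vertex lies in at most $f$ base edges. The least number of vertices meeting all base edges is the domination number.

Let $Q=400f^32^f$. Replace each vertex by $Q$ clones, and each base edge by the $Q^f$ edges obtained by picking one clone of each of its vertices. Thus $N=n_0Q^f$. Put $\kappa=Q\kappa_0$ and $\eps_0=Q^{1-f}/f$. A dominating set of size at most $\kappa_0$ gives (Yes).

Suppose that the domination number exceeds $401\kappa_0$, and take at most $200\kappa$ intersecting families. For each family that has a common vertex, mark one such vertex. At most $400\kappa_0$ original vertices have at least half of their clones marked. More than $\kappa_0$ base edges avoid all of these, as otherwise $401\kappa_0$ vertices would meet every base edge. So more than $\kappa_0(Q/2)^f$ edges contain no marked vertex.

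Now consider a family with no common vertex, and fix a member $x$. For each $w\in x$, fix a member $x_w$ that misses $w$. Every member contains some $w\in x$ together with a vertex of $x_w$, so it contains one of at most $f^2$ pairs. A pair lies in at most $fQ^{f-2}$ edges. All such families therefore contain at most $200\kappa f^3Q^{f-2}=\frac12\kappa_0(Q/2)^f$ edges in total. More than $\frac12\kappa_0(Q/2)^f\ge N/(f2^{f+1})\ge\eps_0N$ edges are left out.
\end{proof}

Fix an instance, with vertex set $V$ and no isolated vertices, so that $|V|\le fN$. By taking disjoint copies of the graph in Theorem~\ref{th:dom}, we may assume that $N$ is larger than any given constant. Asymptotic notation refers to $N\to\infty$, and we use inequalities that hold for large $N$ without further comment.

\subsection{The concatenation}\label{sec:construction}
Define constants $\eps=\eps_0/10$ and $R=\lceil10^4f/\eps\rceil$. Let $D$ be the least power of $2$ with $D\ge N^f$, and put
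\[
P=D^4,\qquad M=P^{3f-1},\qquad K=M\kappa,\qquad t=RMN,\qquad G=t^4 .
\]
Let $W$ be the least power of $2$ with $W\ge G^{41R/\eps_0}$. All these numbers are polynomially bounded in $N$, and
\begin{equation}\label{eq:Kt}
\eps_0t/R\le K\le t/R .
\end{equation}
We will encode $M$ copies of the hypergraph, writing each edge of each copy into $n$ at $R$ random positions.

\smallskip\noindent\emph{Generators.}
Let $H=M+3|V|P\le t$, and put $u_h=1+2^{-th}$ for $h\in[H]$. Name these \emph{generators}, in any order,
\[ y_k\quad(k\in[M]),\qquad p_{v,a,i}\quad(v\in V,\ a\in[3],\ i\in[P]). \]
Let $\Lambda$ be the product of all the $p_{v,a,i}$. A \emph{label} is a pair $\omega=(v,\mathbf i)$ with $v\in V$ and $\mathbf i\in[P]^3$, and we set $\pi(\omega)=p_{v,1,i_1}p_{v,2,i_2}p_{v,3,i_3}$.

\smallskip\noindent\emph{Times.}
Choose a prime $q$ with $|V|P^3<q\le2|V|P^3$, and identify the labels with distinct integers in $[0,q-1]$. Put
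\[
\tau(\omega)=\sum_{h=1}^{f-1}(\omega^h\bmod q)\,(fq)^{h-1},\qquad Z=(fq)^{f-1}=O(N^{f-1}P^{3f-3}).
\]
The map $\tau$ is injective, and a sum of at most $f$ of its values is less than $Z$ and involves no carries in base $fq$. A sum of $f-1$ values thus determines the first $f-1$ power sums of the labels modulo $q$. By Newton's identities, it determines the labels themselves. (This is a standard construction of generalized Sidon sets.)

For $0\le\sigma\le Z$, let $\alpha_\sigma=\pi(\omega)$ if $\sigma=\tau(\omega)$ for some label $\omega$, and let $\alpha_\sigma=1$ otherwise. For $0\le\rho\le Z$, let $\gamma_\rho=\pi(\omega_1)\cdots\pi(\omega_{f-1})$ if $\rho=\sum_i\tau(\omega_i)$ for some $f-1$ labels on distinct vertices, and let $\gamma_\rho=1$ otherwise. Each $\alpha_\sigma$ and each $\gamma_\rho$ is a product of distinct generators $p_{v,a,i}$. Put
\[ A_\sigma=\Lambda^\sigma\alpha_\sigma,\qquad C_\rho=\Lambda^\rho\gamma_\rho,\qquad \delta_0=A_ZC_Z,\qquad L=6W(Z+1). \]
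For later use, note that
\begin{equation}\label{eq:Zsmall}
12(Z+1)|V|P=O(N^fP^{3f-2})\le M .
\end{equation}

\smallskip\noindent\emph{Targets.}
For each $k\in[M]$ and $v\in V$, choose a label $\omega_{k,v}$ on the vertex $v$, uniformly and independently. A \emph{target} is a pair $(k,x)$, where $k\in[M]$ and $x$ is an edge. We call $k$ its \emph{copy}, and define
\[
\tau_{k,x}=\sum_{v\in x}\tau(\omega_{k,v}),\qquad
\delta_{k,x}=y_k\,\Lambda^{\tau_{k,x}}\prod_{v\in x}\pi(\omega_{k,v}).
\]
Let $d_{k,x}\in\Z^H$ be the vector of exponents in this product. Distinct targets have distinct vectors.

\smallskip\noindent\emph{Blocks.}
Assign $R$ of the indices $j\in[t]$ to each target, and call the indices \emph{blocks}. Choose $z_1,\dots,z_t\in[W]$ uniformly and independently. If block $j$ belongs to $(k,x)$, put
\[ \delta_j=\delta_{k,x},\qquad d_j=d_{k,x},\qquad e_j=3W(\tau_{k,x}+1)+z_j . \]

Define $n$ by \eqref{eq:concat}. By \eqref{eq:Zsmall}, each of $\delta_0,\dots,\delta_t$ is a product of at most $t$ generators. Hence $1\le\delta_j\le3/2$ and $2^G\delta_j\in\Z$. Since $3W\le e_j\le L-2W$, the number $n$ is an integer with $\lambda(n)=L$. It can be computed in time polynomial in $N$.

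\subsection{A short chain from a small cover}

\begin{lem}\label{lem:yes}
In case \textup{(Yes)}, we have $s(n)\le t+2K$ for all random choices.
\end{lem}

\begin{proof}
We maintain a number, the \emph{main line}, which starts at $1$ and is doubled $L$ times in all. Call each doubling a \emph{tick}. If we perform $th$ ticks starting from $z$ and then add $z$, we obtain $2^{th}u_hz$. So an extra factor $u_h$ costs one addition and occupies at most $t^2$ ticks.

Divide the ticks into $2Z+2$ epochs of $3W$ ticks each. In chronological order, these are the \emph{forward epochs} $0,\dots,Z$, followed by the \emph{backward epochs} $Z,\dots,0$. Put $A_{-1}=C_{-1}=1$. During the first third of forward epoch $\sigma$, multiply the main line by $A_\sigma/A_{\sigma-1}$. During the last third of backward epoch $\rho$, multiply it by $C_\rho/C_{\rho-1}$. Because of the factor $\Lambda$, each of these quotients is a product of at most $6|V|P$ generators, with no inverses, and so it fits in the time allowed. By \eqref{eq:Zsmall}, these multiplications cost at most $M$ additions. If nothing else is added, the final value is $\delta_02^L$.

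Let $U$ be a set of at most $\kappa$ vertices meeting every edge. For $k\in[M]$ and $v\in U$, put $\sigma=\tau(\omega_{k,v})$. The main line equals $2^{3W\sigma+2W}A_\sigma$ at the end of the middle third of forward epoch $\sigma$, and that third consists of ticks alone. One addition of two of its terms therefore produces
\[ F_{k,v}=2^{3W\sigma+2W}A_\sigma\,y_k . \]
We set these numbers aside. They cost at most $K$ additions.

Now let block $j$ belong to $(k,x)$. Pick $v\in x\cap U$, and put $\sigma=\tau(\omega_{k,v})$ and $\rho=\tau_{k,x}-\sigma$. Add $F_{k,v}$ to the main line when $3W\rho+W+z_j$ ticks remain, which is in the middle third of backward epoch $\rho$. This increases the final value by
\[
F_{k,v}\cdot2^{3W\rho+W+z_j}C_\rho=2^{e_j}\,y_k\Lambda^{\sigma+\rho}\alpha_\sigma\gamma_\rho=\delta_j2^{e_j}.
\]
Doing this for every block gives a chain for $n$ of length at most $L+M+K+t$.
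\end{proof}

\subsection{A small cover from a short chain}
A \emph{run} is a set $\{2^e\mu:e\in I\}$, where $\mu\in[1,2)$ is its \emph{mantissa} and $I$ is an interval of nonnegative integers. The next proposition says that a short chain for a random concatenation yields a few runs from which almost all the summands can be recovered.

\begin{prop}\label{prop:recover}
Let $t,K,W,L$ be positive integers with $K\le t/3$ and $W\ge G^{41t/K}$, where $G=t^4$. Fix $\delta_0,\dots,\delta_t\in[1,3/2]$ with $2^G\delta_j\in\Z$, and integers $E_1,\dots,E_t\in[G,L-2W]$. Put $e_j=E_j+z_j$, with $z_1,\dots,z_t$ independent and uniform in $[W]$, and define $n$ by \eqref{eq:concat}. Then the following holds with probability tending to $1$ as $t\to\infty$, uniformly in the other data.

If $s(n)\le t+3K$, there are two families of runs, called forward and backward, such that:
\begin{itemize}
\item[i)] there are at most $60K$ runs, their sizes add up to at most $4L$, and their elements are at most $n$;
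\item[ii)] for all but at most $5K$ indices $j\in[t]$, some element $a$ of a forward run and some element $c$ of a backward run satisfy $\bigl|\ln\bigl(ac/(\delta_j2^{e_j})\bigr)\bigr|\le2^{-G/2}$.
\end{itemize}
\end{prop}

By \eqref{eq:Kt}, the proposition applies to our $n$ for every choice of labels. Put $m=60K$. Suppose that runs as in the proposition are given. Call a block \emph{matched} if it satisfies (ii), and choose one forward and one backward run that witness this. If their intervals are $I$ and $I'$, then
\begin{equation}\label{eq:position}
e_j\in I+I'+\{0,1,2\}.
\end{equation}
The matched blocks are now the edges of a bipartite multigraph $\Gamma$ whose vertices are the runs. Choose a rooted spanning forest of $\Gamma$. Give each root the vector $0\in\Z^H$. If a run is joined by block $j$ to a parent with vector $g$, give it the vector $d_j-g$.

\begin{lem}\label{lem:exact}
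For every matched block $j$, the vectors of its two runs add up to $d_j$.
\end{lem}

\begin{proof}
It suffices to show that the alternating sum $w\in\Z^H$ of the $d_j$ around any cycle of $\Gamma$ is zero. The entries of $w$ are at most $m(Z+1)\le t^2$ in absolute value. The logarithms of the mantissas cancel around the cycle, so by (ii) the number $\theta=\sum_hw_h\ln u_h$ is within $m2^{-G/2}$ of a multiple of $\ln2$. Suppose that $w\neq0$. We have $2^{-th-1}\le\ln u_h\le2^{-th}$ and $2^t\ge8t^2$, so the first nonzero entry of $w$ dominates, and $2^{-tH-2}\le|\theta|\le1/4$. This is impossible, since $tH\le t^2$ and $G=t^4$.
\end{proof}

From here on, the mantissas play no role. The generators $y_k$ ensure that few pairs of vectors can add up to a target. We prove this by the usual induction for the number of edges in a subgraph of a hypercube.

\begin{lem}\label{lem:pairs}
Let $X,X'\subset\Z^H$ be finite, and put $r=|X|+|X'|\ge1$. At most $Nr\log_2r$ pairs $(g,g')\in X\times X'$ have $g+g'$ equal to the vector of a target.
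\end{lem}

\begin{proof}
Suppose that some such pair belongs to copy $k$. Define the height of an element of $X$ to be its $y_k$-coordinate, and the height of an element of $X'$ to be minus its $y_k$-coordinate. Pairs belonging to copy $k$ have heights differing by one, and pairs belonging to other copies have equal heights. Cut between the two heights of the given pair, obtaining nonempty parts of sizes $r_1\le r_2$. All pairs crossing the cut belong to copy $k$, and each element lies in at most $N$ of those. By induction, the number of pairs is at most $N(r_1\log_2r_1+r_2\log_2r_2+r_1)\le Nr\log_2r$.
\end{proof}

Call a run \emph{long} if it has more than $W/P$ elements. Call a vector a \emph{hub} if it is the vector of a long run, or if it is the vector of more than $D$ runs. By part (i) of the proposition, the number of hubs is at most
\begin{equation}\label{eq:hubs}
24(Z+1)P+m/D\le MD^{-1/2},
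\end{equation}
where we used $m\le60MN$ and $D\ge N^3$.

\begin{lem}\label{lem:hub}
With probability $1-o(1)$, the following holds for all families of runs as in Proposition~\ref{prop:recover} and all the choices made above. At most $\eps t$ matched blocks use two runs whose vectors are both non-hubs.
\end{lem}

\begin{proof}
Condition on the labels. Divide the nonnegative integers into \emph{cells} of $W/P$ consecutive elements. At most $t$ cells meet $[0,L]$. Record the following data for each run:
\begin{itemize}
\item whether it is forward or backward;
\item its parent in the forest and the block joining them, unless it is a root;
\item whether it is long and, if not, the cell containing the least element of its interval.
\end{itemize}
There are at most $t^{5m}$ possible records. A record determines the vector of every run, and hence the hubs.

Fix a record. A non-hub is the vector of at most $D$ runs. By Lemma~\ref{lem:pairs}, at most $D^2Nm\log_2m$ pairs consisting of a forward and a backward run have non-hub vectors that add up to the vector of a target. Each such pair can serve only the $R$ blocks of that target. Neither run is long, so by \eqref{eq:position} it can serve block $j$ only if $z_j$ lies in a set of at most $5W/P$ values determined by the record.

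Let $p_j$ be the probability that $z_j$ lies in one of the sets so attached to $j$. Then
\[
\sum_jp_j\le R\cdot D^2Nm\log_2m\cdot\frac5{D^4}=\frac{300\,t\kappa\log_2m}{D^2}\le\frac tD .
\]
The $z_j$ are independent, so the probability that at least $\eps t$ of these events occur is at most $(\mathrm{e}/(\eps D))^{\eps t}\le D^{-\eps t/2}$. On the other hand, $t\le D^{12f}$ and $m\le60t/R$ give
\[ t^{5m}\le D^{3600ft/R}\le D^{0.36\eps t}. \]
A union bound over the records completes the proof.
\end{proof}

Call two distinct targets $(k,x)$ and $(k',x')$ \emph{incompatible} if $k\ne k'$ or $x\cap x'=\varnothing$. The \emph{difference} of this ordered pair is $d_{k,x}-d_{k',x'}$. Call a collection of incompatible pairs \emph{scattered} if no copy occurs in two different pairs.

\begin{lem}\label{lem:relation}
With probability $1-o(1)$ over the labels, there is no scattered collection of $\nu$ ordered incompatible pairs, with $1\le\nu\le50f$, whose differences add up to zero.
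\end{lem}

\begin{proof}
If some pair has $k\ne k'$, the $y_k$-coordinate of the sum is nonzero. So we need only consider collections in which each pair consists of two disjoint edges in one copy. There are at most $(MN^2)^\nu$ of these for each $\nu$.

Fix one. On the coordinates $p_{v,a,i}$, the sum of the differences is a multiple of the all-ones vector, coming from $\Lambda$, plus $6f\nu$ signed unit vectors. There are more than $6f\nu$ coordinates, so the sum vanishes only if the unit vectors cancel in pairs. These unit vectors come from distinct triples $(k,v,a)$. They are therefore independent, and each is uniform among $P$ possibilities. The probability of cancellation is at most $(6f\nu)!\,P^{-3f\nu}$. As $M=P^{3f-1}$, the total probability is $O(N^2/P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Reduce $\varphi$ to the problem of Lemma~\ref{lem:gap}, construct $n$, and put $s=t+2K$. Lemma~\ref{lem:yes} gives (i). By \eqref{eq:Kt}, we have $t+3K\ge(1+\eta)s$ for $\eta=\eps_0/(2R)$. With probability $1-o(1)$, the conclusions of Proposition~\ref{prop:recover} and Lemmas~\ref{lem:hub} and \ref{lem:relation} all hold. We assume that they do and that $s(n)\le t+3K$, and we show that (No) fails.

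Call a target \emph{served} if one of its blocks is matched and uses a run whose vector is a hub. The number of targets that are not served is at most $(5K+\eps t)/R\le2\eps MN$. By Lemma~\ref{lem:exact}, each served target has a representation
\[ d_{k,x}=g+h, \]
where $h$ is a hub and $g$ is the vector of a run. Fix one representation for each, and group the served targets according to $g$. There are at most $m$ groups. Choose a maximal collection of disjoint incompatible pairs, each pair lying within a group.

We claim that this collection has fewer than $\eps MN/2$ pairs. Suppose otherwise. Each copy occurs in at most $N$ of the pairs, so a greedy choice gives a scattered subcollection of at least $\eps M/4$ pairs. The difference of each pair is the difference of its two hubs. Regard the pair as an edge joining those hubs, allowing loops and parallel edges.

This multigraph has a cycle of length at most $50f$. Indeed, by \eqref{eq:hubs} it has a subgraph of minimum degree at least $\eps\sqrt D/4$. Without such a cycle, that subgraph would have at least $(\eps\sqrt D/4-1)^{25f}>M$ vertices, as $M=D^{12f-4}$. Order each pair on the cycle according to the direction of travel. The differences then add up to zero, contrary to Lemma~\ref{lem:relation}. This proves the claim.

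Discard the targets that are not served and those in the chosen pairs, at most $3\eps MN$ in all. By maximality, what remains of each group lies in a single copy and is an intersecting family of edges. There are at most $60M\kappa$ groups. Fewer than a third of the copies contain more than $180\kappa$ of these families, and fewer than a third contain more than $9\eps N$ discarded targets. In any other copy, at most $180\kappa$ intersecting families contain all but at most $9\eps N<\eps_0N$ edges. So (No) fails.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:exact} and \ref{cor:approx}]
Each algorithm in question distinguishes $s(n)\le s$ from $s(n)>(1+\eta)s$ for the pairs $(n,s)$ above, provided $c$ is small enough. For the additive error, note that $s\ge t$ and $\log_2n\le t^{O(1)}$. A deterministic algorithm thus gives $\NP\subseteq\mathsf{coRP}$, which implies $\NP=\mathsf{ZPP}$. A randomized algorithm gives $\NP\subseteq\mathsf{BPP}$, which implies $\NP=\mathsf{RP}$.
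\end{proof}

\section{Recovering the blocks of a random concatenation}\label{sec:recover}

In this section we prove Proposition~\ref{prop:recover}. We keep its notation, assume that $t$ is large, and write $B_j=\delta_j2^{e_j}$, with $B_0=\delta_02^L$. Note that $\lambda(n)=L$ and $\lambda(B_j)=e_j$. We may assume that $s(n)\le2t$.

A shortest chain has distinct terms, and we always list them in increasing order. In an increasing chain, step $i$ is a \emph{doubling} if $a_i=2a_{i-1}$, and it is \emph{proper} otherwise. Fix summands as in \eqref{eq:chain} with $a_{i'}\ge a_{i''}$, taking $i'=i''=i-1$ for a doubling. We begin with a weak form of a classical estimate \cite[\S4.6.3]{Knuth}.

\begin{lem}\label{lem:proper}
An increasing chain $a_0,\dots,a_\ell$ has at most $5(\ell-\log_2a_\ell)$ proper steps. Its terms therefore split into at most $5(\ell-\log_2a_\ell)+1$ runs.
\end{lem}

\begin{proof}
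At a proper step, $a_i\le a_{i-1}+a_{i-2}\le3a_{i-2}$. If there are $r$ proper steps, we can choose at least $r/2$ of them with no two consecutive. Hence $a_\ell\le2^\ell(3/4)^{r/2}$, and the bound follows from $\log_2(4/3)>2/5$.
\end{proof}

Now take a shortest chain for $n$. Form the directed multigraph on $\{0,\dots,\ell\}$ with two arcs $i'\to i$ and $i''\to i$ for each step. Then $a_i$ is the number of paths from $0$ to $i$. Let $c_i$ be the number of paths from $i$ to $\ell$. The next lemma is the transposition principle for addition chains \cite{KP,Olivos}.

\begin{lem}\label{lem:transpose}
Some shortest chain for $n$ contains all of $c_0,\dots,c_\ell$.
\end{lem}

\begin{proof}
By minimality, every $i<\ell$ has an outgoing arc. We have $c_\ell=1$, and $c_i$ is the sum of the $c_k$ over the arcs $i\to k$. Evaluating these sums for $i=\ell-1,\dots,0$ takes $2\ell-\ell=\ell$ additions and ends with $c_0=n$.
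\end{proof}

Call step $i$ \emph{far} if $a_{i''}\le2^{-G}a_{i'}$, and in that case call $i''\to i$ a \emph{far arc}. Let $F$ be the number of far steps. For a set $X$ of far arcs, let $a_i^X$ count the paths from $0$ to $i$ that use no far arc outside $X$. Write $\wt a_i=a_i^\varnothing$. Thus $\wt a_i=\wt a_{i'}$ at a far step, and $\wt a_i=\wt a_{i'}+\wt a_{i''}$ at any other step.

\begin{lem}\label{lem:truncate}
We have $F\le s(n)$ and $(1-F2^{-G})a_i\le\wt a_i\le a_i$. The numbers $\wt a_i$ form a union of at most $5(s(n)-F)+6$ runs, of total size at most $\ell+1$.
\end{lem}

\begin{proof}
Each far step loses at most a factor $1-2^{-G}$, which gives the inequalities for $\wt a_i$. Far steps are proper, so $F\le10t$ by Lemma~\ref{lem:proper}, and hence $\wt a_\ell>n/2\ge2^{L-1}$. The distinct numbers $\wt a_i$, once sorted, form an addition chain of length at most $\ell-F$. Therefore $\ell-F\ge L$, that is, $F\le s(n)$. Applying Lemma~\ref{lem:proper} to this chain gives the last claim.
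\end{proof}

The \emph{weight} of a far arc $i''\to i$ is $a_{i''}c_i$, the number of paths from $0$ to $\ell$ through it. Number the far arcs so that their weights satisfy $w_1\ge\dots\ge w_F$, and let $X_k$ consist of the first $k$ of them. Put
\[
T_k=a_\ell^{X_k}-a_\ell^{X_{k-1}},\qquad\text{so that}\qquad n=\wt a_\ell+T_1+\dots+T_F .
\]

\begin{lem}\label{lem:terms}
We have $(1-2F2^{-G})w_k\le T_k\le w_k$. In particular, $0<T_{k'}\le2T_k$ whenever $k'\ge k$.
\end{lem}

\begin{proof}
Let the $k$th far arc be $i''\to i$. The difference $w_k-T_k$ counts the paths from $0$ to $\ell$ through this arc that also use the $k'$th far arc for some $k'>k$. Those that use a far arc before reaching $i''$ number $(a_{i''}-\wt a_{i''})c_i\le F2^{-G}w_k$.

Next fix $k'>k$, and let $Y$ be the number of paths from $i$ to $\ell$ through the $k'$th far arc. Entering $i$ by the arc from $i'$ shows that $a_{i'}Y\le w_{k'}\le w_k$. Hence $a_{i''}Y\le2^{-G}w_k$. Summing over $k'$ finishes the proof.
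\end{proof}

The next lemma shows that, apart from a small amount of data, each far step carries just one free parameter.

\begin{lem}\label{lem:plan}
To each shortest chain for $n$ one can attach a \emph{plan}, drawn from a set of size at most $G^{22t}$ that does not depend on $n$. The plan determines $F$ and $\wt a_\ell$. For each $k$, the plan and the integers $\lambda(T_1),\dots,\lambda(T_k)$ determine $T_k$.
\end{lem}

\begin{proof}
Put $b_i=\lambda(\wt a_i)$ and $v_i^X=a_i^X/2^{b_i}$. A doubling leaves $v^X$ unchanged. So $v_i^X$ depends only on the \emph{anchor} of $i$, the largest index up to $i$ that is $0$ or a proper step. The \emph{offset} of a proper step is $o_i=b_{i'}-b_{i''}$. If the step is not far, then $-2\le o_i\le G+2$.

The plan lists the proper steps in order, without their actual indices. For each one it records which earlier entries of the list (or $0$) are the anchors of $i'$ and $i''$, whether the step is far, and its offset if it is not. The plan also records the numbering of the far arcs and the value $b_\ell\in\{L-1,L\}$. There are at most $10t$ proper steps, with at most $G^2$ choices for each, and there are at most $(2t)!$ numberings. This gives the stated count.

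We have $v_0^X=1$. At a proper step that is not far,
\[ v_i^X=2^{b_{i'}-b_i}\bigl(v_{i'}^X+2^{-o_i}v_{i''}^X\bigr). \]
The factor in front is determined by the plan, because $v_i^\varnothing\in[1,2)$. At a far step, $v_i^X=v_{i'}^X+2^{-o_i}v_{i''}^X$ if its far arc lies in $X$, and $v_i^X=v_{i'}^X$ otherwise. So the plan and the offsets of the arcs in $X$ determine $a_\ell^X$. In particular, the plan determines $\wt a_\ell$.

A path uses each arc at most once. Hence $T_k=2^{-o}Y$, where $o$ is the offset of the $k$th far arc and $Y>0$ is determined by the plan and the offsets of the first $k-1$ far arcs. Given those, $\lambda(T_k)$ determines $o$ and $T_k$. The claim follows by induction on $k$.
\end{proof}

Call $z=(z_1,\dots,z_t)$ \emph{separated} if $|e_j-e_{j'}|\ge10G$ for all $j\ne j'$. This fails with probability at most $20Gt^2/W=o(1)$. For separated $z$, we compare the two sides of
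\[ \wt a_\ell+T_1+\dots+T_F=B_0+B_1+\dots+B_t \]
from the top down. Put the \emph{terms} $T_1,\dots,T_F$ in one queue, in that order. Put the \emph{blocks} $B_1,\dots,B_t$ in another, in decreasing order. At any stage, let $\Sigma_T$ and $\Sigma_B$ be the sums of the two queues. Then
\begin{equation}\label{eq:Delta}
\Delta:=\Sigma_B-\Sigma_T=\wt a_\ell-B_0+\sum(\text{terms removed})-\sum(\text{blocks removed}).
\end{equation}
Let $T$ and $B$ be the first entries of the queues. By Lemma~\ref{lem:terms} and separation,
\begin{equation}\label{eq:tails}
T\le\Sigma_T\le2FT,\qquad B\le\Sigma_B\le(1+2^{-9G})B .
\end{equation}
Until both queues are empty, we make one of the following moves.
\begin{enumerate}
\item If no block is left, or if $\lambda(T)>\lambda(B)+2G$, remove $T$. Here $|\Delta|\in[T/2,2FT]$.
\item If no term is left, or if $\lambda(T)<\lambda(B)-2G$, remove $B$. Here $|\Delta|\in[B/2,2B]$.
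\item If $|\lambda(T)-\lambda(B)|\le2G$ and $|\Delta|\ge2^{\lambda(B)-G}$, remove both. Here $|\Delta|\le2^{\lambda(B)+3G}$.
\item If $|\lambda(T)-\lambda(B)|\le2G$ and $|\Delta|<2^{\lambda(B)-G}$, remove both, and call the block \emph{fresh}.
\end{enumerate}
In the first three moves, the position of whatever is removed can nearly be read from $\Delta$. Only a fresh block brings new information.

\begin{lem}\label{lem:fresh}
With probability $1-o(1)$, the vector $z$ is separated and, if $s(n)\le2t$, every shortest chain for $n$ has at least $t-K$ fresh blocks.
\end{lem}

\begin{proof}
Given a separated $z$ and a shortest chain, write down a \emph{transcript}. It consists of the plan, the order of the blocks, and the type of each move, together with these integers:
\begin{itemize}
\item $\lambda(T)-\lambda(|\Delta|)$ for a move of type (1);
\item $\lambda(B)-\lambda(|\Delta|)$ for a move of type (2) or (3);
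\item $\lambda(T)-\lambda(B)$ for a move of type (3) or (4).
\end{itemize}
All of these integers lie in $[-3G,3G]$. There are at most $3t$ moves, with at most $G^3$ possibilities for each. So there are at most $G^{40t}$ transcripts.

The transcript and the values $z_j$ of the fresh blocks determine $z$. To see this, replay the moves. Before each move we know everything that has been removed, so we know $\Delta$ by \eqref{eq:Delta}. The transcript then gives $\lambda$ of whatever is removed next, using $z_j$ if the move has type (4). For a block $B_j$, this is $e_j$, which determines $z_j$ and $B_j$. For a term, it determines the term by Lemma~\ref{lem:plan}.

Consequently, at most $G^{40t}W^{t-K}$ separated vectors $z$ admit a shortest chain with $s(n)\le2t$ and fewer than $t-K$ fresh blocks. They form a fraction at most $G^{40t}W^{-K}\le G^{-t}$ of $[W]^t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:recover}]
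Assume the conclusion of Lemma~\ref{lem:fresh}, and suppose that $s(n)\le t+3K$. Each fresh block is removed along with its own term. So every shortest chain has $F\ge t-K$, and hence $s(n)-F\le4K$.

Fix a shortest chain, and let the forward runs be those that Lemma~\ref{lem:truncate} gives for it. Let the backward runs be those that the same lemma gives for the chain of Lemma~\ref{lem:transpose}. There are at most $2(20K+6)\le60K$ runs. Their total size is at most $2(\ell+1)\le4L$, and their elements are at most $n$. This proves (i).

In the fixed chain, at most $K$ blocks are not fresh, and at most $F-(t-K)\le4K$ moves have type (1). Consider a fresh block $B_j$, removed along with $T_k$, such that the next move, if there is one, does not have type (1). All but at most $5K$ blocks are of this kind.

If $k<F$, then $\lambda(T_{k+1})<e_j-2G$. Otherwise separation would force the next move to have type (1). So, at the move that removes $B_j$, the bounds \eqref{eq:tails} give
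\[
|T_k-B_j|\le|\Delta|+(\Sigma_B-B_j)+(\Sigma_T-T_k)\le\bigl(2^{-G}+2^{-9G}+2F2^{-2G}\bigr)B_j .
\]
Let the $k$th far arc be $i''\to i$. By Lemma~\ref{lem:terms}, $T_k$ equals $a_{i''}c_i$ up to a factor $1+O(t2^{-G})$. By Lemma~\ref{lem:truncate}, applied to both chains, $a_{i''}$ and $c_i$ are within such a factor of an element of a forward run and an element of a backward run, respectively. The total relative error is $O(t2^{-G})$, which proves (ii).
\end{proof}

\section{Summary of Complexity Results}\label{sec:summary}

By Theorem~\ref{th:main}, deciding whether $\ell(n)\le\ell$ is $\NP$-hard under randomized reductions. The problem lies in $\NP$, since a shortest chain has at most $2\lambda(n)$ steps. Nearby problems behave as follows.

\medskip
$\bullet$ For each fixed $s$, one can decide in polynomial time whether $s(n)\le s$. By Lemma~\ref{lem:proper}, only $(2+\log_2 n)^{O(s)}$ chains need to be examined. So the number of small steps in our instances has to grow.

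\medskip
$\bullet$ Brauer's method \cite{Brauer} approximates $\ell(n)$ within a factor $1+o(1)$ in polynomial time. Corollary~\ref{cor:approx} therefore cannot hold with a constant factor for $\ell(n)$ in place of $s(n)$.

\medskip
$\bullet$ With a list of targets, the problem is $\NP$-complete under deterministic reductions, by Theorem~\ref{th:DLS}. We leave open whether this is true for a single target. Our lower bound counts the possible positions of the blocks, and it does not identify positions that work.

\medskip
$\bullet$ We do not treat chains that may also subtract. Lemmas~\ref{lem:truncate} and \ref{lem:terms} use the fact that every path contributes positively to $n$.

\end{document}
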